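# Morita-invariant Turaev–Viro theory for all finite tensor categories, and gauge invariance of Kuperberg's invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a non-compact framed 3-dimensional TQFT, and an invariant of closed framed 3-manifolds, from the 2-category of exact module categories over an arbitrary finite tensor category. No semisimplicity, unimodularity or pivotal structure is needed. The theory can be computed from any single member of the Morita class. It recovers the Turaev–Viro invariants, their non-semisimple spherical versions, and Kuperberg's invariants. Consequently all Kuperberg invariants are Morita invariant, which answers a question of Chang, Ng and Wang.

## 1. Introduction

The ground field $\Bbbk$ is algebraically closed, of any characteristic.

### Previous results

Let $\mathcal A$ be a spherical fusion category of nonzero dimension. Fuchs, Galindo, Jaklitsch and Schweigert [FGJS] define a state sum $\mathrm{St}$ from the pivotal bicategory of spherical $\mathcal A$-module categories and prove $\mathrm{St}=\mathrm{TV}_{\mathcal A}$. This shows intrinsically that the Turaev–Viro invariant is unchanged by *pivotal* Morita equivalence; see also [Mü, TV].

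For non-semisimple *spherical* finite tensor categories, there is a 3-manifold invariant $\mathcal K_{\mathcal C}$ [CGPT], which extends to a non-compact TQFT [CGPV1]. Bridges, Cui and Geer [BCG] recently identified $\mathcal K_{\mathcal C}$ with the renormalized Reshetikhin–Turaev invariant of the Drinfeld center. Hence it depends only on the center as a ribbon category. Without sphericality there are two-dimensional constructions [KST, MSWY, HSS]. The full dualizability theorem of [DSS] gives three-dimensional theories only for separable categories.

Kuperberg [Ku] defined an invariant $K(M,f,H)$ of a framed 3-manifold for every finite-dimensional Hopf algebra $H$. Chang, Ng and Wang asked whether it is *gauge invariant*, that is, depends only on the tensor category $\operatorname{Rep}H$ [CNW, Question 1.1]. For general $H$ this is known for manifolds of genus one and a family of genus two [CNW], and for the Weeks manifold and the 3-torus [CWZ].

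### New results

Let $\mathrm{Cob}$ be the category of closed stably framed surfaces and those framed 3-dimensional cobordisms in which every component has nonempty incoming boundary. Cobordisms are taken up to diffeomorphism and homotopy of the framing, both relative to the boundary. A *non-compact framed TQFT* is a symmetric monoidal functor $\mathrm{Cob}\to\mathrm{Vect}$.

**Theorem A.** *Let $\mathcal C$ be any finite tensor category. Let $\mathfrak B$ be the 2-category of indecomposable exact $\mathcal C$-module categories, or any nonempty full sub-2-category. The linear 2-category $\mathfrak B$, with no further structure, determines a non-compact framed TQFT $Z_{\mathfrak B}$ and an invariant $\tau_{\mathfrak B}(M,f)\in\Bbbk$ of closed connected framed 3-manifolds.*

*Every inclusion $\mathfrak B'\subset\mathfrak B$ of such 2-categories induces an isomorphism $Z_{\mathfrak B'}\cong Z_{\mathfrak B}$, and $\tau_{\mathfrak B'}=\tau_{\mathfrak B}$.*

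Write $Z_{\mathcal C}$ and $\tau_{\mathcal C}$ when $\mathfrak B$ consists of the regular module alone. They therefore depend only on the Morita class of $\mathcal C$.

**Theorem B.**

1. *If $\mathcal C$ is spherical, $Z_{\mathcal C}$ is isomorphic to the TQFT of [CGPV1] applied to the underlying oriented cobordisms, and $\tau_{\mathcal C}(M,f)=\mathcal K_{\mathcal C}(M)$. In particular, for $\mathcal A$ as above,*
$$\tau_{\mathcal A}(M,f)=\dim(\mathcal A)\,\mathrm{TV}_{\mathcal A}(M)=\dim(\mathcal A)\,\mathrm{St}(M).$$
2. *For every closed connected framed 3-manifold $(M,f)$ there is a framing $f'$ of $M$ such that $K(M,f,H)=\tau_{\operatorname{Rep}H}(M,f')$ for all finite-dimensional Hopf algebras $H$.*

We do not claim that $f'=f$. We only use that $f'$ is independent of $H$.

**Corollary C.**

1. *The invariants $\mathrm{TV}$ and $\mathcal K$ are unchanged by all Morita equivalences, pivotal or not.*
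2. *For every $(M,f)$, the invariant $K(M,f,H)$ depends only on the Morita class of $\operatorname{Rep}H$. In particular it is gauge invariant.*

Gauge invariance over an arbitrary field follows by extension of scalars.

The use of admissible graphs, cutting maps and chromatic maps follows [CGPT, CGPV1]. Colouring regions by module categories follows [Mü, FGJS]. The link between Radford's theorem and 3-framings is due to [DSS], and string-nets for singular foliations appear in [HSS]. The main new ingredients are a transport of skein spaces along homotopies of stable framings (Proposition 4) and an exchange argument that makes the handle maps well defined (Lemma 6).

## 2. Algebra

Call the objects $i,j,\dots$ of $\mathfrak B$ *colours*. Write composition in diagrammatic order, as $\otimes:\mathfrak B_{ij}\times\mathfrak B_{jl}\to\mathfrak B_{il}$. For finitely many colours, $\bigoplus\mathfrak B_{ij}$ is an indecomposable finite multitensor category. We use these consequences [EGNO, Chs. 4, 6, 7]:

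- each $\mathfrak B_{ij}$ is nonzero, and each unit $\mathbf 1_i$ is simple;
- $\otimes$ is exact in each variable;
- projectives coincide with injectives, and are closed under duals and under tensoring with any 1-morphism.

Write $X^{(m)}$, $m\in\mathbb Z$, for the iterated duals, with
$$\mathrm{ev}:X^{(1)}\otimes X\to\mathbf 1,\qquad \mathrm{coev}:\mathbf 1\to X\otimes X^{(1)}.$$
Replacing 1-morphisms by words in iterated duals, we may assume that composition and duality are strict. We often omit colours from the notation.

Let $e:Q_i\to\mathbf 1_i$ be a projective cover. Its socle $D_i$ is invertible. For projective $P\in\mathfrak B_{ii}$, Nakayama duality gives perfect pairings
$$\langle\ ,\ \rangle:\operatorname{Hom}(D,P)\times\operatorname{Hom}(P,\mathbf 1)\to\Bbbk,\qquad \langle fu,w\rangle=\langle u,wf\rangle; \tag{1}$$
see [FSS, SS, SW]. By Yoneda's lemma, $D$ with these pairings is unique up to unique isomorphism. For dual bases $u_a,w_a$ put
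$$\Lambda_P=\sum_a w_a\otimes u_a:\ P\otimes D\to P.$$

Bending a strand twice gives an isomorphism
$$\rho:\operatorname{Hom}(X\otimes P,\mathbf 1)\to\operatorname{Hom}(P\otimes X^{(-2)},\mathbf 1).$$
The next lemma is the form of Radford's theorem [ENO, FSS] that we need.

**Lemma 1.** *There are unique natural isomorphisms $r_X:D\otimes X\to X^{(4)}\otimes D$ such that $\langle\rho'u,\rho w\rangle=\langle u,w\rangle$ for projective $P$, where $\rho'$ is the composite*
$$\operatorname{Hom}(D,X\otimes P)\cong\operatorname{Hom}(X^{(1)}\otimes D,P)\xrightarrow{\,-\circ r\,}\operatorname{Hom}(D\otimes X^{(-3)},P)\cong\operatorname{Hom}(D,P\otimes X^{(-2)}).$$
*They satisfy $r_{X\otimes Y}=(1\otimes r_Y)(r_X\otimes1)$. The isomorphisms $s:D_i\to D_i^{(2)}$ of trace one carry $r$ to $r^{(2)}$. Under the resulting identification $D=D^{(4)}$, the map $r_D$ is a scalar $q\in\Bbbk^\times$ independent of the colour.*

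*Proof.* The condition says that $\rho'$ is the inverse transpose of $\rho$. This is natural in the injective object $P$, so it is induced by a unique isomorphism $r$. Bending is natural in $X$, and bending $X\otimes Y$ is the same as bending $X$ and then $Y$. Hence $r$ is natural and multiplicative.

Double dualization is an automorphism of $\mathfrak B$. By uniqueness of (1), there are isomorphisms $y_i:D_i\to D_i^{(2)}$ carrying $r$ to $r^{(2)}$. A closed $D$-loop carrying $y$ can therefore be slid across any strand, using $r$ at the crossings. Since $\mathfrak B_{ij}\ne0$, its value $\mathrm{ev}\,(y_i\otimes1)\,\mathrm{coev}$ is independent of $i$. Dividing $y$ by this nonzero value gives $s$. The scalar $r_D$ slides across strands in the same way. ∎

The next lemma is a many-colour version of the existence of chromatic maps [CGPV2].

**Lemma 2.** *For colours $i,j$ there are a projective $G\in\mathfrak B_{ji}$ and a map $\kappa:Q_j\to G\otimes D_i\otimes G^{(-1)}$ such that, for all $Y\in\mathfrak B_{ij}$,*
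$$(1_Y\otimes\mathrm{ev})(\Lambda_{Y\otimes G}\otimes1)(1_Y\otimes\kappa)=1_Y\otimes e. \tag{2}$$

*Proof.* Both sides are natural in $Y$, so we may take $Y$ projective. Let $\bar w_a:G\to Y^{(-1)}$ and $\bar u_a:D\otimes G^{(-1)}\to Y$ be the mates of dual bases for $Y\otimes G$. Then (2) reads
$$\sum_a(\bar w_a\otimes\bar u_a)\,\kappa=\mathrm{coev}\circ e\ \in\operatorname{Hom}(Q,Y^{(-1)}\otimes Y).$$

The functor $F(U,V)=\operatorname{Hom}(Q,U\otimes V)$ is exact in each variable. It therefore extends to an exact functor on $\mathfrak B_{ji}\boxtimes\mathfrak B_{ij}$ [EGNO, §1.11], represented by a projective object. Thus
$$F(U,V)\cong\bigoplus_l\operatorname{Hom}(G_l,U)\otimes\operatorname{Hom}(G'_l,V)$$
for finitely many projectives $G_l,G'_l$.

By (1), $\operatorname{Hom}(G_l,Y^{(-1)})$ is dual to $\operatorname{Hom}(D\otimes G_l^{(-1)},Y)$. So the $l$-th component of $\mathrm{coev}\circ e$ is a map
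$$\operatorname{Hom}(D\otimes G_l^{(-1)},Y)\to\operatorname{Hom}(G_l',Y),$$
natural in $Y$. It is precomposition with some $h_l:G'_l\to D\otimes G_l^{(-1)}$. Equivalently, this component is $\sum_a\bar w_a\otimes\bar u_ah_l$, with the bases taken for $G_l$.

Put $\kappa_l=1_{G_l}\otimes h_l\in F(G_l,D\otimes G_l^{(-1)})$. Then $G=\bigoplus G_l$ and $\kappa=\sum\kappa_l$ satisfy (2). ∎

## 3. Skein spaces

### 3.1 Definition

A *stable framing* of an oriented surface $\Sigma$ is a map $n:\Sigma\to S^2$ with an orientation-preserving isomorphism $T\Sigma\cong n^*TS^2$. Up to contractible choice, this is a framing of $\mathbb R\oplus T\Sigma$. A cooriented surface in a framed 3-manifold has one, with $n$ the unit normal. A framing of $\Sigma\times I$ amounts to a path of stable framings.

Write $S^2=\mathbb R^2\cup\{\infty\}$, with $\infty$ a vertical direction in $\mathbb R^3$. Fix a nonzero constant vector field on $\mathbb R^2$; it has a zero of index $2$ at $\infty$. Also fix a tangent direction at $\infty$. Let $v$ be the pullback of the vector field to $\Sigma$.

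The stable framing is *generic* if $\infty$ is a regular value of $n$. Each *singular point* $p\in n^{-1}(\infty)$ then has a sign and a distinguished tangent direction, both obtained from $dn$. The index of $v$ at $p$ is twice the sign. Nonsingular stable framings of a disc with fixed boundary values form an empty or contractible space.

A *graph* on $\Sigma$ has coloured faces, edges labelled by 1-morphisms, and coupons labelled by 2-morphisms. Coupons are upright with respect to $v$. Along an edge, the label $X$ becomes $X^{(1)}$ whenever the tangent makes a counterclockwise half-turn relative to $v$.

In a disc without singular points we can straighten $v$ and evaluate a graph by the planar calculus for rigid categories [FY, KST]. Different straightenings differ by bending strands and taking double duals. So it makes sense to say that a linear combination of graphs evaluates to zero.

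A *$D$-line* is an oriented edge whose label is $D$ wherever it points along $v$; we identify all $D^{(2m)}$ by $s$. It may cross *over* another edge, by means of the coupon $r^{\pm1}$. Lemma 1 and the invertibility of $D$ give these rules:

- a $D$-line slides over edges and coupons;
- a small $D$-circle equals $1$, and $D$-lines admit oriented saddle moves;
- a crossing of two $D$-lines equals $q^{\pm1}$ times its oriented smoothing, according to its sign.

We require exactly one edge, the *leg*, to end at each singular point, tangent to the distinguished direction. The leg is a $D$-line, oriented away from a positive point and towards a negative point.

A graph is *admissible* if each component of $\Sigma$ contains an edge with projective label. The space $Z(\Sigma)$ is spanned by admissible graphs, modulo isotopy and two kinds of relation.

- **(R1)** A linear combination of graphs that agree outside a disc without singular points, and evaluate to zero inside it, is zero.
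- **(R2)** An edge passing a singular point on the side opposite the leg may be moved across the point, so that it passes under the leg.

In both cases, each component must contain part of a projective edge outside the disc of the relation. The labels in (R2) match: index $\pm2$ changes the rotation by four half-turns, and $r$ compensates for this. Relations and isotopies supported in small discs generate all relations.

By (R2), an extra turn of a leg around its singular point can be replaced by a curl. It therefore multiplies the graph by $q^{\pm1}$, where the sign depends only on the direction of the turn.

**Lemma 3.** *Let $c\subset\Sigma$ be an embedded curve missing the singular points. Then $Z(\Sigma)$ is presented by the graphs in which a projective edge crosses $c$, modulo those relations that leave such a crossing outside their disc.*

*Proof.* Let $Z'$ be the space so presented. Given an admissible graph $\Gamma$, choose a generic embedded arc $\beta$ from $c$ to a projective edge. Push the edges met by $\beta$ back along it and across $c$. Call the result of this *finger move* $\Gamma^\beta$.

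If $\beta$ and $\beta'$ are disjoint, then $\Gamma^\beta=\Gamma^{\beta,\beta'}=\Gamma^{\beta'}$ in $Z'$. Otherwise, follow $\beta$ to its first intersection with $\beta'$ and continue along $\beta'$. A push-off of this arc misses $\beta'$ and meets $\beta$ fewer times than $\beta'$ does. By induction, $\Gamma^\beta\in Z'$ is independent of $\beta$.

For a relation in a small disc, choose $\beta$ to miss the disc. Thus $\Gamma\mapsto\Gamma^\beta$ is well defined, and it inverts $Z'\to Z(\Sigma)$. ∎

### 3.2 Transport

**Proposition 4.** *A path of stable framings with generic ends induces an isomorphism of skein spaces, called transport, with the following properties.*

1. *It depends only on the homotopy class of the path, and respects concatenation.*
2. *It changes a graph only near the support of the path.*
3. *For a path induced by an isotopy of $\Sigma$, it is the action of the isotopy.*
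4. *A loop supported in a disc and representing a generator of $\pi_3SO(3)$ acts by $q^{\pm1}$.*

*Proof.* Along a path of generic framings, move the graph by an isotopy that follows the singular points and their directions. Keep the coupons upright as $v$ varies. This respects the relations and depends only on the homotopy class of the path among generic framings.

*Births.* A general path meets finitely many walls, where $\infty$ crosses a line of fold values of $n$. A pair $p_+,p_-$ of singular points is then born or dies. The local involution of the fold exchanges these points and their directions.

Define birth by clearing a small disc and inserting an embedded $D$-line from $p_+$ to $p_-$ that is symmetric under this involution. Two such arcs differ by $m$ turns at $p_+$ and $-m$ turns at $p_-$, so they give the same element. An edge can be moved across the inserted arc by applying (R2) at both ends. Hence birth is well defined, and it is locally constant along the wall.

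To invert birth, we may assume by local constancy that $p_\pm$ lie on a horizontal segment and that both directions point upwards. The inserted arc is then a cap. Define death by joining the two legs with a cup that passes over every edge it meets, and erasing the singular points. The new crossings compensate for the change in $v$. Death respects (R1) by naturality of $r$, and it turns (R2) into the sliding of a crossing along a $D$-line.

Death after birth adds a small $D$-circle, so it is the identity. Birth is also surjective: clear the segment using (R2), and apply a saddle move to the two legs.

*Homotopies.* By transversality, a generic two-parameter family has only two further events: two folds at distinct points, and a cusp. Births in disjoint discs commute.

At a cusp, $n(x,y)=(x^3-xy,y)$ in suitable coordinates. Between the two walls there are three singular points $p_1,p_2,p_3$, of alternating signs, on a horizontal line. Generically their directions all point into the same half-plane. One birth gives the old leg at $p_3$ and an arc joining $p_1,p_2$. The other gives the old leg at $p_1$ and an arc joining $p_2,p_3$. These graphs differ by a saddle move. This proves (1), and (2) and (3) are clear from the construction.

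For (4), perform a birth, turn the direction at $p_+$ once, and perform a death. This acts by $q^{\pm1}$. The preimage of $\infty$ is an unknot with framing $\pm1$. So the loop has Hopf invariant $\pm1$ and generates $\pi_3SO(3)\cong\pi_3S^2$. ∎

Small perturbations now define $Z(\Sigma)$ for all stable framings. The group of diffeomorphisms of $\Sigma\times I$ fixing $\Sigma\times0$ is connected ([Ce1] for the sphere, [Wa] otherwise). So every framed cobordism that admits a product structure has a well-defined transport.

### 3.3 The sphere

Let $\mathsf S$ be the unit sphere in $\mathbb R^3$, cooriented inwards. It has one singular point, which is positive. The complement of that point is a plane in which $v$ is constant and points upwards. We choose the fixed direction at $\infty$ so that the leg arrives from straight below.

For projective $P$, let $[u,w]$ be the graph consisting of $u:D\to P$ followed by $w:P\to\mathbf 1$.

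**Lemma 5.** *The rule $E[u,w]=\langle u,w\rangle$ defines an isomorphism $E:Z(\mathsf S)\to\Bbbk$.*

*Proof.* Apply Lemma 3 to a horizontal line. Evaluate a graph below and above the line to obtain $u$ and $w$. Relations away from the line preserve $\langle u,w\rangle$. Moving a coupon or an extremum across the line preserves it by (1). Modulo these moves, (R2) takes the leftmost strand around the back of the sphere and replaces $[u,w]$ by $[\rho'u,\rho w]$. This preserves the pairing by Lemma 1. Hence $E$ is well defined.

Choose $\iota:D_i\to Q_i$ with $\langle\iota,e\rangle=1$, and put $\omega_i=[\iota,e]$. Every $w$ factors through $e$, and $\operatorname{Hom}(D_i,Q_i)=\Bbbk\iota$. So $[u,w]=\langle u,w\rangle\omega_i$ for $P\in\mathfrak B_{ii}$.

Finally, take a nonzero projective $X\in\mathfrak B_{ij}$ and $w=\mathrm{ev}:X\otimes X^{(-1)}\to\mathbf 1_i$. Choose $u$ with $\langle u,w\rangle=1$. Then $\omega_i=[u,w]=[\rho'u,\rho w]=\omega_j$. ∎

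Write $\omega$ for this generator.

## 4. Handles

### 4.1 Standardization and exchange

For $k=1,2,3$ we will fix a model $k$-handle $h_k$. This is a framed 3-ball, viewed as a cobordism with corners from a surface $F_k$ to a surface $F'_k$. We will also give a rule $z$ that replaces *suitable* graphs on $F_k$ by linear combinations of graphs on $F'_k$.

Let $W:\Sigma\to\Sigma'$ be a framed cobordism with one $k$-handle, whose core is given up to isotopy. A *standardization* consists of an orientation-preserving identification of the handle with $h_k$, and a homotopy from its framing to the model framing.

Since $W$ deformation retracts to $\Sigma\cup h_k$, the homotopy extends to one that makes the framing $I$-invariant on the remainder $(\Sigma\setminus F_k)\times I$. The extension is unique up to homotopy. On $\Sigma$ it can be supported near $F_k$.

We transport along this homotopy, apply $z$, and transport back. By Proposition 4, the result does not change when the standardization varies continuously. The rules for disjoint handles commute.

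We say that a standardized $k$-handle *cancels* if the following holds. Whenever it is followed by a $(k+1)$-handle whose attaching sphere meets its belt sphere once transversally, the composite sends every suitable graph to its transport along the resulting product cobordism.

**Lemma 6 (exchange).** *Suppose that the maps for $(k+1)$-handles are well defined and independent of standardizations, and that all standardized $k$-handles cancel. Let $z,z'$ be the rules for standardized handles on two disjoint parallel copies of the core of $W$. Then $z(\Gamma)=z'(\Gamma)$ in $Z(\Sigma')$ for every graph $\Gamma$ suitable for both.*

*Proof.* Attach both handles, and then the $(k+1)$-handle whose core is the region between their cores. This is another handle decomposition of $W$. The last handle cancels either of the first two. Applied to $z'z\Gamma=zz'\Gamma$, it therefore gives both $z(\Gamma)$ and $z'(\Gamma)$. ∎

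Any two standardizations can be moved onto disjoint parallel cores. So once the rule defines a map on $Z(\Sigma)$, Lemma 6 shows that this map is independent of the standardization.

### 4.2 Index 3

Let $h_3$ be the unit ball, with $F_3=\mathsf S$ and $z=E$. Orientation-preserving identifications of a ball with $h_3$ are isotopic. Given one, there are two classes of homotopies of the framing, since $\pi_1SO(3)=\mathbb Z/2$. They differ by the loop induced by a full rotation of the ball. This loop acts trivially by Proposition 4(3). So the map is independent of the standardization.

### 4.3 Index 2

The equator divides $\mathsf S$ into a regular cap and a singular cap. Fix labels on the equator whose product $P$ is projective. Graphs on the regular cap, modulo relations, form $\operatorname{Hom}(P,\mathbf 1)$. By (R1) and (R2), graphs on the singular cap are spanned by $\operatorname{Hom}(D,P)$.

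Gluing the caps and applying $E$ gives the perfect pairing (1). Hence the copairing $\sum_aw_a\otimes u_a$ is a canonical element of the tensor product of the two cap spaces.

Let $F_2\subset\mathbb R^3$ be a vertical cylinder, cooriented inwards. Let $F'_2$ consist of its two ends closed off by the two caps, and let $h_2$ be the region in between. A graph is suitable if a projective edge crosses the middle circle. The rule $z$ cuts the graph along that circle and inserts the copairing.

A graph on the cylinder acts on the two cap spaces by mutually transposed maps, because both pairings evaluate the same graph on the sphere. So moving part of a graph across the middle circle does not change $z$, provided a projective crossing remains. By Lemma 3, $z$ defines a map on $Z(\Sigma)$.

Suppose that a cancelling 3-handle follows. The two handles together form a ball that deformation retracts to $h_2$. We can therefore homotope the framing, relative to $h_2$, to the Euclidean picture in which one end of the cylinder is closed by a standard cap. The composite acts on the graph in that cap by
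$$w\mapsto\sum_a\langle u_a,w\rangle w_a=w\qquad\text{or}\qquad u\mapsto\sum_a\langle u,w_a\rangle u_a=u.$$
The product cobordism just translates the cap, so this is its transport. Thus 2-handles cancel. By Lemma 6 their maps are independent of standardizations.

### 4.4 Index 1

**The model.** Draw the left side of (2) in a rectangle with constant $v$. The strands $Y,G$ end in the coupon $w_a$. The $D$-edge of $\kappa$ enters the coupon $u_a$. From there $Y$ continues to the top, and $G$ returns to $\kappa$.

Apply a birth and a saddle move to the $D$-edge, so that $\kappa$ is joined to a negative singular point and $u_a$ to a positive one. Choose a disc around $w_a$, and a disc around $u_a$ and the positive point. Homotope through generic framings so that these discs become the standard caps, carrying $w_a$ and $u_a$. Now replace the caps by the cylinder $F_2$.

We obtain a stably framed one-holed torus $T$ with a graph. Cutting this graph along $F_2$ recovers the left side of (2), up to transport and a fixed power of $q$. The graph has two disjoint parts:

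- an arc labelled $Y$;
- a $G$-loop through $\kappa$, with its $Q$-edge and its leg.

Let $A\subset T$ be an annulus around the loop that contains the leg and misses the $Y$-arc. Let $\gamma$ be the graph in $A$. For later use, traverse the loop by leaving $\kappa$ along $G$. It then has rotation number $-1$, and the negative point lies on its right.

Replace $A$ by two discs $B_0,B_1$, the *feet*, with $B_1$ on the side of the $Q$-edge. This turns $T$ into a disc $R$, in which the $Y$-arc separates the feet. The $Y$-arc makes no net half-turns, and $v$ is constant near $\partial R$. Hence $v$ has index zero around each foot, and the stable framing extends over the feet without singular points.

Since $\pi_2SO(3)=0$, the framing extends over a 1-handle $h_1$ from $F_1=B_0\sqcup B_1$ to $F'_1=A$. A graph is suitable if $B_0$ is empty and $B_1$ contains just a *tail*, meaning the $Q$-edge ending in $e$. The rule $z$ replaces the feet by $(A,\gamma)$, using the $G$ and $\kappa$ for the colours of the feet.

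Let $V$ be the cobordism from $R$ to the rectangle formed by $h_1$, the 2-handle, and the reversed homotopies. It is a product cobordism between nonsingular discs. By Proposition 4(4), its transport preserves the evaluation of graphs up to a fixed power of $q$. By (2), the composite of the rules sends $1_Y\otimes e$ to itself times another fixed power of $q$.

Both exponents are determined by the framings alone. We change the framing inside $h_1$ by an element of $\pi_3SO(3)$ so that they agree. This fixes the model, independently of $\mathfrak B$.

**Cancellation.** The rule $z$ respects relations and transports supported off the feet. Suppose that a cancelling 2-handle follows. Isotope its attaching circle so that it crosses $A$ as in the model. A neighbourhood of the two handles is then a copy of $V$. As $V$ deformation retracts to $h_1$, we can homotope its framing to the model framing, relative to $h_1$.

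The disc $R$ is a neighbourhood of the feet and an arc joining them. Fuse the edges crossing this arc into one edge $Y$. Using relations off the feet, we may now assume that the graph in $R$ consists of the $Y$-arc and the tail. This is the situation of the model, so the handle cancels.

**The map on $Z(\Sigma)$.** By general position, $Z(\Sigma)$ is generated by graphs missing the feet. The relations are those supported off the feet, together with slides of an edge across a foot.

Every such graph is equivalent to a suitable one. To see this, join $B_1$ to a projective edge by an arc. The edges met by the arc have a projective product $P$. The epimorphism $e\otimes1:Q\otimes P\to P$ splits, and inserting a splitting grows a tail.

Let $\Gamma_1,\Gamma_2$ be suitable graphs, or linear combinations of them, obtained in this way from one graph or from the two sides of one relation. We must show that $z(\Gamma_1)=z(\Gamma_2)$.

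There are a point $x$ on a projective edge in the component of $B_1$, and a point $x_0$ in the component of $B_0$, both off the feet, such that $\Gamma_1$ and $\Gamma_2$ are equivalent by relations supported away from $x$ and $x_0$. Take a parallel standardized handle with small feet next to $x$ and $x_0$, and grow a short tail for it at $x$. These changes take place off the original feet, so they do not affect $z(\Gamma_1)$ or $z(\Gamma_2)$. Lemma 6 gives
$$z(\Gamma_1)=z'(\Gamma_1)=z'(\Gamma_2)=z(\Gamma_2).$$

Thus $z$ defines a map on $Z(\Sigma)$. By Lemma 6 it is independent of the standardization. It is also independent of $G$ and $\kappa$, since the two handles in that lemma may use different choices.

## 5. Proof of Theorem A

**The TQFT.** We use Cerf theory in the form that also underlies [CGPV1]; see [Ce2, GK, Ju]. Suppose that every component of $W$ has nonempty incoming boundary. Then $W$ has Morse functions with distinct critical values and no critical points of index $0$. Any two are joined by a generic path without such critical points. The only events along the path are exchanges of critical values and births or deaths of cancelling pairs.

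Given such a function, define $Z(W)$ by composing the maps of §4 and transports. This is locally constant in the function. Exchanges do not change it, since disjoint handles commute. Births and deaths do not change it, since 1-handles and 2-handles cancel. A homotopy of the framing is absorbed into the standardizations. The construction respects gluing and disjoint unions, so $Z$ is a non-compact framed TQFT.

**The invariant.** Use the Gauss maps to identify the outward-cooriented unit sphere with $\mathsf S$. Their stable framings then differ by a half-turn of each tangent plane. Fix the counterclockwise homotopy between them, and use it to regard $\omega$ as a state on the outward-cooriented sphere.

Given $(M,f)$, standardize the framing on a ball $B\subset M$ and set
$$\tau_{\mathfrak B}(M,f)=Z(M\setminus \operatorname{int}B)(\omega)\in Z(\varnothing)=\Bbbk .$$
As in §4.2, this is independent of the choices. By Proposition 4(4), changing $f$ by a generator of $\pi_3SO(3)$ multiplies it by $q^{\pm1}$.

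**Morita invariance.** It suffices to treat the case where $\mathfrak B'$ has a single colour $0$. The inclusion of graphs $J:Z_{\mathfrak B'}(\Sigma)\to Z_{\mathfrak B}(\Sigma)$ commutes with transport and with the three handle rules, and it preserves $\omega$. Hence $J$ is a monoidal natural transformation, and $\tau_{\mathfrak B'}=\tau_{\mathfrak B}$. It remains to invert $J$ for connected $\Sigma$.

First let $\Gamma$ be a graph in which a point $x$ lies in a face of colour $0$. Join $x$ to the singular points by fixed arcs, and clear these arcs using (R2). By naturality of $r$, this respects relations supported off $x$. A disc neighbourhood $\Delta$ of the arcs now contains only legs and faces of colour $0$.

Fix a nonempty system of arcs cutting $\Sigma\setminus\Delta$ into discs. Make a projective edge cross the first arc by a finger move. Fuse the edges crossing each arc, and evaluate the graph in each disc. Since all arcs end in faces of colour $0$, the result is an admissible $\mathfrak B'$-graph $\Phi_x(\Gamma)$.

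Moving a coupon across an arc changes $\Phi_x(\Gamma)$ by a relation in $\mathfrak B'$. By the proof of Lemma 3, $\Phi_x$ is independent of the finger move and respects relations supported off $x$. It is the identity on $\mathfrak B'$-graphs, and $J\Phi_x(\Gamma)=\Gamma$.

Suppose that $x'$ also lies in a face of colour $0$. The same procedure, with an additional arc ending at $x'$, turns $\Gamma$ into a $\mathfrak B'$-graph by relations supported off both points. So $\Phi_x(\Gamma)=\Phi_{x'}(\Gamma)$.

Now let $\Gamma$ be arbitrary. Choose a projective edge $P$ with an adjacent face of colour $j$, and a nonzero $X\in\mathfrak B_{0j}$. The epimorphism
$$\mathrm{ev}\otimes1:X^{(1)}\otimes X\otimes P\to P$$
splits. Inserting a splitting creates a small face of colour $0$. Define $\Phi(\Gamma)$ by applying $\Phi_x$, with $x$ in this face.

Creating two such faces at disjoint places shows that $\Phi$ is independent of the choices. Creating the face outside the disc of a relation shows that $\Phi$ respects the relation. Hence $\Phi=J^{-1}$. ∎

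## 6. Proof of Theorem B

### 6.1 Spherical categories

A spherical finite tensor category has a nondegenerate two-sided modified trace $\mathsf t$ on its projectives. The TQFT of [CGPV1] assigns to a surface its admissible skein module. A 3-handle acts by evaluation with $\mathsf t$, and a 2-handle by the copairing of $\mathsf t$. A 1-handle inserts a loop along its belt circle, joined to a projective edge by a chromatic map.

In (1), take $D=\mathbf 1$ and $\langle u,w\rangle=\mathsf t(uw)$. Identify $X^{(2)}$ with $X$ by the pivotal structure. The pairing is invariant under rotation [CGPV1, Lemma 1.1], so the uniqueness in Lemma 1 makes $r$ the identity.

Consequently $D$-lines are invisible, (R2) is an isotopy, $Z(\Sigma)$ is the admissible skein module, and transport is trivial. Our maps for 3-handles and 2-handles are theirs.

Applying $e$ to the defining identity of a chromatic map based on $Q$ gives (2). For the resulting $\kappa$, our 1-handle map is also theirs. The invariant $\mathcal K_{\mathcal C}(M)$ is the value of the punctured manifold on a sphere graph with evaluation $1$ [CGPV1]. Thus $\tau_{\mathcal C}=\mathcal K_{\mathcal C}$. The last assertion follows from [CGPT, Theorem 2.7] and [FGJS]. ∎

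### 6.2 Kuperberg's invariant

We recall the definition in the conventions of [CNW, §3] and [CWZ, §3]. Let $S$ be the antipode of $H$. Choose $\Lambda\in H$ and $\lambda^R\in H^*$ with $\lambda^R(\Lambda)=1$ and
$$\Lambda h=\varepsilon(h)\Lambda,\qquad \lambda^R(h_{(1)})h_{(2)}=\lambda^R(h)1.$$
Define the distinguished grouplikes $\alpha$ and $g$ by
$$h\Lambda=\alpha(h)\Lambda,\qquad h_{(1)}\lambda^R(h_{(2)})=\lambda^R(h)g.$$
Our $\alpha$ is Kuperberg's, and is the inverse of the one in [CNW]. Put
$$\Lambda_{m-1/2}=\Lambda_{(1)}\alpha^m(\Lambda_{(2)}),\qquad \lambda_{m-1/2}=\lambda^R(\,\cdot\,g^m).$$
Then $\lambda=\lambda_{1/2}$ satisfies $h_{(1)}\lambda(h_{(2)})=\lambda(h)1$ and $\lambda(\Lambda)=1$. The map $S^2$ multiplies each of $\Lambda,\lambda$ by $\alpha(g)^{\pm1}$. By Radford's formula, the tilt map has two expressions:
$$\mathsf T(h)=g^{-1}S^2(h)g=\alpha(h_{(1)})\,S^{-2}(h_{(2)})\,\alpha^{-1}(h_{(3)}). \tag{3}$$

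A framed Heegaard diagram of $(M,f)$ consists of the following data on a Heegaard surface $\Sigma$.

- Oriented lower curves $\eta$ and upper curves $\mu$, meeting at right angles.
- A vector field $b$, representing the first vector of $f$. It has one zero of index $2$. It also has one zero of index $-1$ on each curve, the *base point*, where the curve follows the outgoing separatrices.
- Disjoint cooriented *twist fronts*, recording the rotation of the second vector of $f$ about the first. Each front is closed or ends at base points, and there is one transverse end at each base point.

For a point $p$ on a curve $c$, let $\theta_c(p)$ be the rotation of the tangent relative to $b$, in full turns. Let $\phi_c(p)$ be the signed number of fronts crossed. Both are counted from the base point. Write $\theta_c,\phi_c$ for the totals, where the front at the base point contributes $\pm\frac12$. They satisfy
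$$\theta_\eta=\phi_\eta,\qquad\theta_\mu=-\phi_\mu. \tag{4}$$

To compute $K(M,f,H)$, distribute the iterated coproduct of $\Lambda_{\theta_\eta}$ over the intersection points along each $\eta$. At $p\in\eta\cap\mu$ apply
$$S^{\,2(\theta_\eta(p)-\theta_\mu(p))+1/2}\ \mathsf T^{\,\phi_\eta(p)-\phi_\mu(p)}.$$
Then multiply along each $\mu$, apply $\lambda_{-\theta_\mu}$, and take the product of the results.

**Step 1: the data of §2 for $\operatorname{Rep}H$.** Forgetting the module structures turns a graph into a tensor network of vector spaces. An element $h\in H$ acts on $X^{(m)}$ as $S^m(h)$ acts on $X$, transposed when $m$ is odd. The isomorphism $s$ is the identity of the underlying line.

The natural maps $\Lambda_P$ are given by the action of a nonzero element of $H$. Linearity of the $w_a$ shows that it is a right integral, which we take as $\Lambda$. Linearity of the $u_a$ shows that $D$ has character $\alpha$.

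Being natural and multiplicative, $r$ is the action of a grouplike element $g'$. Lemma 1 says that $\rho$ and $\rho'$ preserve dual bases, which reads
$$\Lambda_{(1)}\otimes S^{-2}(\Lambda_{(2)})=\Lambda_{(2)}\otimes g'^{-1}\Lambda_{(1)}.$$
Applying $\lambda^R$ to the first factor gives $g'=g$. In particular $q=\alpha(g)$.

For $x\in Q$ put $\lambda_x(h)=\mathrm{ev}\big((h\otimes1)\kappa(x)\big)$, where $h$ acts on $G$. Equation (2) says that $\Lambda_{(1)}\lambda_x(\Lambda_{(2)})=e(x)1$. The map $H^*\to H$, $\xi\mapsto\Lambda_{(1)}\xi(\Lambda_{(2)})$, is bijective by the Larson–Sweedler theorem. Hence
$$\lambda_x=e(x)\lambda. \tag{5}$$
So a $G$-loop through $\kappa$ applies $\lambda$ to the product of the elements inserted on it, and ends its tail in $e$.

**Step 2: two vector fields.** From now on, give $\Sigma$ the orientation opposite to the one used to measure $\theta$. Define $v_0$ by turning $b$ once counterclockwise on crossing each front positively. Define $v_1$ by turning it once clockwise instead. The rotation of $\mu$ relative to $v_0$, and of $\eta$ relative to $v_1$, is
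$$\vartheta_\mu(p)=-\theta_\mu(p)-\phi_\mu(p),\qquad\vartheta_\eta(p)=-\theta_\eta(p)+\phi_\eta(p).$$
At each base point, one of $v_0,v_1$ has index $-2$ and the other has index $0$.

Away from the zeros of $b$, the normal of $\Sigma$ lies on the equator orthogonal to the first frame vector, and $\phi$ measures its longitude. Along this equator, a field on $S^2$ whose only zero is a pole is the meridional field turned by plus or minus the longitude. So, up to homotopy, $v_0$ and $v_1$ are the fields of the stable framing of $\Sigma\subset(M,f)$ for the two choices of pole.

For such a field, a curve bounding a disc in a handlebody has odd rotation number. Indeed, the number is $\pm1$ once the disc is standardized as a 2-handle, and moving singular points across the curve changes it by even amounts.

Push $\mu$ off its base point to either side. The two rotation numbers relative to $v_0$ are odd, they differ by the index of $v_0$, and their mean is $0$ by (4). So the index is $-2$. The push-off with the base point on its left has rotation number $+1$. The same holds for $\eta$ and $v_1$.

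Replace every curve by this push-off. Orient the fronts so that positive crossings go from left to right. By the index computation, the non-closed fronts run from upper base points to lower base points. The pushed curves cross the fronts $\phi_\eta+\frac12$ and $\phi_\mu-\frac12$ times, counted with sign. Any new crossing is counted at the end of its curve.

**Step 3: rewriting $K$.** Expand $\mathsf T^{\phi_\eta(p)}$ by the second expression in (3), and $\mathsf T^{-\phi_\mu(p)}$ by the first. The powers of $\alpha$ telescope along $\eta$, and the powers of $g$ telescope along $\mu$. By (4),
$$\Lambda_{\theta_\eta}=\Lambda_{(1)}\,\alpha^{\phi_\eta+1/2}(\Lambda_{(2)}),\qquad \lambda_{-\theta_\mu}=\lambda(\,\cdot\,g^{\phi_\mu-1/2}).$$
Hence $K$ is the following contraction.

- **(a)** Distribute the coproduct of $\Lambda$ along each $\eta$, over its crossings with both upper curves and fronts. At a front crossing of sign $\pm$, apply $\alpha^{\pm1}$.
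- **(b)** At $p\in\eta\cap\mu$ apply $S^{m(p)}$, where $m(p)=2(\vartheta_\mu(p)-\vartheta_\eta(p))+\frac12$.
- **(c)** Multiply along each $\mu$, inserting $g^{\pm1}$ at each front crossing of sign $\pm$. Then apply $\lambda$.

**Step 4: computing $\tau$.** Choose a generic stable framing of $\Sigma$ with field $v_0$. It has one positive singular point, and a negative point beside each $\mu$. By Step 2, after a homotopy through generic framings, each $\mu$ has a neighbourhood equal to the model annulus $A$. Its $G$-loop runs against the orientation of $\mu$.

Thus $\Sigma$ is obtained from $\mathsf S$ by standard 1-handles. Start with $\omega=[\iota,e]$, branch its $Q$-edge into tails, and attach these handles.

Next drag the negative points along the fronts to the lower base points. For a closed front, create a pair of singular points, drag the negative one around the front, and annihilate the pair. This changes $v_0$ into $v_1$. Transport lays a $D$-line over the graph along every front.

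Each $\eta$ now has rotation number $+1$. After a further homotopy through generic framings, it is the middle circle of a standard 2-handle. Cutting along it puts the singular cap on its left, beside the negative point. Annihilate these two singular points. The resulting sphere has only the original singular point. Identify it with $\mathsf S$ and attach a 3-handle.

These operations define a framing $f'$ of $M$ that is independent of $H$. We read off the resulting tensor network by Step 1.

Each cut inserts the coproduct of $\Lambda$, which acts on the $D$-lines by $\alpha^{\pm1}$. This is (a). Any finger moves needed for the cut leave the network unchanged, since $\mathrm{ev}$ and $\mathrm{coev}$ are $H$-linear.

Where $\mu$ crosses a front from left to right, its $G$-loop passes under the $D$-line from right to left. The crossing is $r$, which inserts $g$. The opposite crossing inserts $g^{-1}$. Since the loop runs against $\mu$, the inserted elements multiply from left to right along $\mu$. Together with (5), this is (c).

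To read the labels along $\eta$, we turn the field so that $\eta$ points to the right. The label at $p$ is an even dual of $G$ exactly when $\mu$ then points downwards. By the half-turn rule, it is $G^{(m(p)+c_\mu+c_\eta)}$, where $c_\mu,c_\eta$ are even integers depending only on the curves. This is (b), up to powers of $S^2$ applied to $\Lambda$ and $\lambda$. Those contribute powers of $q$, as do turns of legs and crossings between $D$-lines.

Finally, by (5) every tail ends in the $H$-linear map $e$. Elements inserted on a tail therefore act through the counit. The tails contract to $e$, and $\langle\iota,e\rangle=1$. We conclude that
$$\tau_{\operatorname{Rep}H}(M,f')=q^N K(M,f,H),$$
with an integer $N$ independent of $H$. Changing $f'$ by an element of $\pi_3SO(3)$ removes the factor $q^N$. This proves Theorem B. ∎

Corollary C follows from Theorems A and B. For its first part, use that every closed oriented 3-manifold has a framing, and that the dimension of a fusion category is Morita invariant [EGNO].
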